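\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cY}{{\mathcal Y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Eyring--Kramers Law in the Averaging Setup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60F10 Secondary: 34C29, 37D20, 37D35, 60J60}
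\keywords{averaging, large deviations, exit times, metastability, expanding maps, Markov processes.}

\begin{abstract}\noindent
We find the sharp asymptotics of the time which the slow motion in fully coupled averaging needs in order to escape from a stable equilibrium of the averaged system. If the optimal escape path is unique and nondegenerate then this time is asymptotically exponential with mean $(R\ve)^{-1}e^{\Delta/\ve}$, and we compute the constant $R$. Previously only the exponent $\Delta$ was known. The slow motion may have any dimension and the fast motion may be deterministic. We assume neither reversibility nor smoothness of the quasipotential at the saddle, and the continuous time result includes irreversible diffusions with small noise.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

Let $U$ be a Morse function on $\bbR^d$ and let $dX_t=-\nabla U(X_t)dt+\sqrt{2\ve}\,dw_t$. Suppose that the process starts near a local minimum $a$ and that the lowest point on the boundary of its basin is a single saddle $z$, where the Hessian $U''$ has the negative eigenvalue $-\lambda$. The Eyring--Kramers law says that the time $\tau$ needed to get over the saddle satisfies
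\begin{equation}\label{1.1}
E\tau=(1+o(1))\frac{2\pi}{\lambda}\sqrt{\frac{|\det U''(z)|}{\det U''(a)}}\,e^{(U(z)-U(a))/\ve}\quad\mbox{as }\ve\to0 .
\end{equation}
It was proved in \cite{BEGK} and \cite{HKN}, and then extended to irreversible processes with an explicit Gibbs structure (see \cite{LMS}, \cite{LS}, \cite{BLM}). For a general drift the exponent is given by the Freidlin--Wentzell theory \cite{FW} and the exponential law of exit times goes back to \cite{Da}, while the prefactor was derived by formal expansions in \cite{MS} and \cite{BR}.

In this paper we prove such a law in the averaging setup, where the slow motion
\begin{equation}\label{1.2}
X^\ve_{n+1}=X^\ve_n+\ve B(X^\ve_n,\xi_n),\quad X^\ve_0=x\in\bbR^d
\end{equation}
is driven by a chaotic fast motion $\xi_n$ whose evolution may depend, in turn, on $X_n^\ve$. For times of order $1/\ve$ the slow motion follows the averaged equation $\dot x=\bar B(x)$, but the fast motion occasionally behaves atypically. Kifer's Erd\H os--R\'enyi law \cite{Ki3} describes the atypical stretches which occur during such times. They have length of order $\ln(1/\ve)$, and so they displace the slow motion very little. If we wait exponentially long then we meet atypical stretches of length of order $1/\ve$. These carry the slow motion from one attractor of the averaged system to another, and so they govern its long time behavior.

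For the time $\tau^\ve$ of such a transition the logarithmic asymptotics
\begin{equation}\label{1.3}
\lim_{\ve\to0}\ve\ln E\tau^\ve=\Delta
\end{equation}
is known for Markov fast motions (Ch.~7 of \cite{FW}), for hyperbolic ones \cite{Ki1}, and in the fully coupled case \cite{Ki2}. Finer limit theorems on the time scale $1/\ve$ were obtained in \cite{Ba} and \cite{DL2}, and mixing rates in the presence of several sinks were estimated in \cite{DL1}. Formal computations of prefactors for finite Markov fast motions can be found in \cite{NC}. We replace (\ref{1.3}) by
\begin{equation}\label{1.4}
E\tau^\ve=(1+o(1))\frac{e^{\Delta/\ve}}{R\ve}\quad\mbox{and}\quad\lim_{\ve\to0}P\{\tau^\ve>sE\tau^\ve\}=e^{-s}
\end{equation}
with an explicit $R$. As far as we know, no result of this precision was proved before for a deterministic fast motion, even for $d=1$ and without coupling. Our theorem applies to fully coupled expanding circle maps, where the only randomness is in $\xi_0$, to fully coupled Markov chains and diffusions, and to uncoupled Axiom A diffeomorphisms and expanding maps with Gibbs measures. As a particular case it yields the Eyring--Kramers law for irreversible diffusions without a Gibbs structure.

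The usual proofs of (\ref{1.1}) do not apply here. No invariant measure of the coupled system is known, and it need not be unique. A diffusion approximation gives in general a wrong value even of $\Delta$. Moreover, for $d\geq2$ the quasipotential need not be twice differentiable at the saddle (see \cite{MS}), so that the determinant in (\ref{1.1}) may have no meaning. We use instead two test functions. One describes the ascent from $a$ and the other the passage over $z$, and they are matched at an intermediate point of the optimal path where both are smooth. The matching is modelled on the treatment of tunnelling in \cite{HS}. We borrow also the method of perturbed test functions (see \cite{FK}), the error function ansatz in the form of \cite{BLM}, and standard pairs \cite{Do}.

Section \ref{sec2} contains the assumptions and the results. The discrete and continuous time cases are proved in Sections \ref{sec3} and \ref{sec4}. In Appendix we construct a Markov representation for each class of fast motions.

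\section{Preliminaries and main results}\label{sec2}

We assume that $B$ and all its derivatives in $x$ are bounded, and we consider three classes of fast motions.

(E) \emph{Expanding maps.} Here $\xi_{n+1}=f(X^\ve_n,\xi_n)\in\bbR/\bbZ$, the maps $f$ and $B$ are $C^\infty$, $\partial_yf(x,y)\geq\lambda_0>1$, and $\xi_0$ is uniformly distributed.

(M) \emph{Markov chains.} Given the past, $\xi_{n+1}$ has the density $\pi(X_n^\ve,\xi_n,\cdot)$ with respect to a fixed probability measure, where $\ln\pi$ and all its derivatives in $x$ are bounded.

(G) \emph{Gibbs measures.} Here $\xi_n=T^n\xi_0$, where $T$ is a mixing subshift of finite type and $\xi_0$ is distributed according to a Gibbs measure with a H\"older potential. The function $B$ and each of its derivatives in $x$ are H\"older continuous in the second variable, uniformly in $x$. By coding \cite{Bow} this includes expanding maps and Axiom A diffeomorphisms on mixing basic sets.

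Let $\xi^x_n$ be the fast motion with the slow variable frozen at $x$, and set
\begin{equation}\label{2.1}
H(x,p)=\lim_{n\to\infty}\frac1n\ln E\exp\sum_{j=0}^{n-1}(p,B(x,\xi_j^x)),
\end{equation}
where $(\cdot,\cdot)$ is the inner product. This function is convex in $p$, $H(x,0)=0$, and $\bar B(x)=H_p(x,0)$ is the averaged vector field. Subscripts $x$ and $p$ denote derivatives. All we need to know about the fast motion is contained in the following statement, proved in Appendix.

\begin{proposition}\label{prop2.1}
In each of the cases (E), (M), (G), after a modification of the system outside of an arbitrarily large ball in $\bbR^d$, there is for small $\ve>0$ a Markov chain $(\tilde X_n,Y_n)$ on a space $\bbR^d\times\cY$ such that $\tilde X_0=x$, $|\tilde X_n-X_n^\ve|\leq C\ve$, all steps of $\tilde X$ are at most $C\ve$, and the following holds. The operators
\[
\cL^\ve(x,p)g(y)=E_{x,y}\big(e^{(p,\tilde X_1-x)/\ve}g(Y_1)\big)
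\]
act on a Banach space $\cB\ni1$ of functions on $\cY$ whose norm dominates the supremum norm, and they are $C^3$ in $(x,p,\ve)$ up to $\ve=0$. The family $\cL=\cL^0$ is $C^\infty$, and $e^{H(x,p)}$ is a simple isolated eigenvalue of $\cL(x,p)$ with an eigenfunction $r$, $\inf r>0$, and a positive eigenfunctional $\nu$.
\end{proposition}

Normalize by $\nu(1)=\nu(r)=1$. Then $H$, $r$ and $\nu$ are smooth in $(x,p)$, and $r=1$ when $p=0$. With $\cL'=\partial_\ve\cL^\ve|_{\ve=0}$ define
\begin{equation}\label{2.2}
\kappa(x,p)=e^{-H}\nu\Big(\cL'r+\sum_j\cL_{p_j}r_{x_j}\Big)-\sum_jH_{x_j}\Big(\frac12H_{p_j}+\nu(r_{p_j})\Big).
\end{equation}
Observe that $\kappa(x,0)=0$. For independent identically distributed $\xi_n$ in (M) we have $\kappa=-\frac12(H_x,H_p)$.

The quasipotential is defined by
\[
V(x,x')=\inf_\gamma\int\sigma(\gamma_t,\dot\gamma_t)dt,\qquad\sigma(x,v)=\sup\{(p,v):\,H(x,p)\leq0\}\geq0,
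\]
where the infimum is over Lipschitz curves from $x$ to $x'$. This is the usual large deviations action minimized over time parametrizations. Its extremals solve
\begin{equation}\label{2.3}
\dot q=H_p(q,p),\quad\dot p=-H_x(q,p).
\end{equation}
We make the following assumptions, writing $V(x)=V(a,x)$.

(A1) The averaged equation has a hyperbolic sink $a$ with basin $\Omega$, and a hyperbolic equilibrium $z\in\partial\Omega$ with exactly one unstable eigenvalue $\lambda$. Near $z$ the basin is one of the two sides of the local stable manifold.

(A2) The number $\Delta=V(z)$ is finite, the well $K=\{x\in\bar\Omega:\,V(x)\leq\Delta\}$ is compact, and $K\cap\partial\Omega=\{z\}$. For $x\in K$ the matrices $H_{pp}(x,p)$ are positive definite and $H(x,p)\to\infty$ as $|p|\to\infty$.

(A3) There is a solution $(q_t,p_t)$, $t\in\bbR$, of (\ref{2.3}) going from $(a,0)$ to $(z,0)$ with $\int(p_t,\dot q_t)dt=\Delta$, and each $x\in K\setminus\{a,z\}$ with $V(a,x)+V(x,z)=\Delta$ is one of the points $q_t$. Along this solution the tangent spaces to the unstable manifold of $(a,0)$ and to the stable manifold of $(z,0)$ have only the flow direction in common.

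In the cases (E) and (G) the condition on $H$ in (A2) holds when $0$ is an interior point of the set of averages of $B(x,\cdot)$ over invariant measures of the frozen map. For instance, this is so for $f=3y+c(x)\sin2\pi y$ and $B=b(x)+\cos2\pi y$ with $|c|\leq1/4$ and $|b|<1$. Assumption (A3) says that the optimal path is unique and nondegenerate, as one always requires in the Laplace method. It is automatic when $d=1$.

\begin{lemma}\label{lem2.2}
Assume (A1)--(A3).

(i) The local stable manifold of $(z,0)$ is the graph $p=-\nabla W(x)$, where $W=\ell^2/2$, $\ell$ is smooth, $\nabla\ell\ne0$, and $\Omega=\{\ell<0\}$ near $z$. Moreover, $(H_{pp}\nabla\ell,\nabla\ell)=2\lambda$ at $(z,0)$.

(ii) The function $V$ is smooth near $a$ and near each $q_t$. There the graph of $\nabla V$ is a piece of the unstable manifold of $(a,0)$, and $p_t=\nabla V(q_t)$. The matrix $V''(a)$ is positive definite, $V$ is bounded away from zero outside of any neighborhood of $a$, and $V(q_t)$ increases strictly.

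(iii) Near $z$ we have $V+W\geq\Delta$, and in $\Omega$ equality holds only at points $q_t$. For large $t$ equality holds at $q_t$, and the kernel of $(V+W)''(q_t)$ is spanned by $\dot q_t$.
\end{lemma}

Denote by ${\det}'$ the product of the nonzero eigenvalues. For large $t$ set
\begin{equation}\label{2.4}
R=\frac{|\dot q_t|}{2\pi}\sqrt{\frac{\det V''(a)}{{\det}'(V+W)''(q_t)}}\;\alpha(t)\beta(t),
\end{equation}
where, with the integrands evaluated at $(q_s,p_s)$,
\begin{align*}
\alpha(t)&=\exp\int_{-\infty}^t\Big(\kappa-\tr H_{px}-\frac12\tr(H_{pp}V'')\Big)ds,\\
\beta(t)&=\lim_{t'\to\infty}\frac1{\sqrt{2W(q_{t'})}}\exp\int_t^{t'}\Big(\kappa-\frac12\tr(H_{pp}W'')\Big)ds.
\end{align*}

\begin{theorem}\label{thm2.3}
Suppose that (A1)--(A3) hold in one of the cases (E), (M), (G). Then $R$ is finite, positive and independent of $t$. For each sufficiently small $\delta>0$ and each initial point $x$ with $V(x)<\Delta$ the time
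\[
\tau^\ve=\min\{n:\,\dist(X^\ve_n,K)\geq\delta\}
\]
satisfies (\ref{1.4}) for all $s\geq0$. Furthermore, $P\{X^\ve_{\tau^\ve}\in\bar\Omega\}\to0$ as $\ve\to0$.
\end{theorem}

The last assertion shows that $\tau^\ve$ is the time of an actual passage out of the basin.

\begin{corollary}\label{cor2.4}
Let $d=1$, $a<z$, and assume (A1) and (A2). Let $p(x)$ be the second root of $H(x,\cdot)$, besides $0$. Then (\ref{1.4}) holds with $\Delta=\int_a^zp(x)dx$ and
\[
R=\frac{\bar B'(z)}{2\pi}\sqrt{\frac{p'(a)}{|p'(z)|}}\,\exp\int_a^z\frac{\kappa-H_{px}-\frac12H_{pp}\,p'(x)}{H_p}\bigg|_{(x,p(x))}dx .
\]
\end{corollary}

Next, we turn to continuous time. Let $\cA(x)$ be generators of nondegenerate diffusions on a compact connected manifold $M$, and let $(X_t^\ve,\xi_t)$ have the generator
\begin{equation}\label{2.5}
\cG=\cA(x)+\ve(B(x,y),\nabla_x)+\frac{\ve^2}2\tr\big(\varsigma(x)\varsigma^*(x)\nabla^2_x\big),
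\end{equation}
where all coefficients are smooth and bounded together with their derivatives. Now $H$ is the principal eigenvalue of $\cL(x,p)=\cA(x)+(p,B(x,\cdot))+\frac12|\varsigma^*(x)p|^2$. With the eigenfunction $r$ and the eigenmeasure $\nu$ normalized as before, set
\begin{equation}\label{2.6}
\kappa=\sum_j\big(\nu(\cL_{p_j}r_{x_j})-H_{x_j}\nu(r_{p_j})\big).
\end{equation}

\begin{theorem}\label{thm2.5}
With these $H$ and $\kappa$, Theorem \ref{thm2.3} and Corollary \ref{cor2.4} hold for the process (\ref{2.5}) and $\tau^\ve=\inf\{t:\,\dist(X_t^\ve,K)\geq\delta\}$.
\end{theorem}

For $\varsigma=0$ this is fully coupled averaging with a fast diffusion. If $M$ is a point then $X^\ve_{t/\ve}$ solves $dX=B(X)dt+\sqrt\ve\,\varsigma(X)dw$ and $\kappa=0$. If, in addition, $B=-\nabla U$ and $\varsigma\varsigma^*=2I$ then $V=U-U(a)$ in the well and $\alpha=1$, and letting $t\to\infty$ in (\ref{2.4}) we recover (\ref{1.1}). We do not treat degenerate optimal paths, nor fully coupled deterministic fast motions of dimension greater than one.

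\section{Discrete time case}\label{sec3}

\subsection{Basic estimates}\label{subsec3.1}
Until the end of the proof of Theorem \ref{thm2.3} we work with the chain of Proposition \ref{prop2.1} and write $X_n$ for $\tilde X_n$. Set $\bP u(t,x,y)=E_{x,y}u(t+\ve,X_1,Y_1)$, the variable $t$ being absent in most cases. For a function $\phi(t,x)$ define
\[
\cE[\phi]=\partial_t\phi+H(x,\nabla\phi),\qquad\cK[\phi]=\frac12\tr\big(H_{pp}(x,\nabla\phi)\nabla^2\phi\big)+\kappa(x,\nabla\phi).
\]
Here $\nabla$ acts in $x$, while $D$ will act in $(t,x)$. Positive constants $c,C$ may change from line to line and do not depend on $\ve$ or $y$.

\begin{lemma}\label{lem3.1}
Let $x$ range over a bounded set and suppose that $\phi$, which may depend on $\ve$, satisfies $|D\phi|+|D^2\phi|\leq C$ and $|D^3\phi|\leq L$, where $1\leq L\leq1/\ve$. Then there is a function
\[
u=u[\phi]=e^{\phi/\ve}\big(r(x,\nabla\phi)+\ve r_1\big)
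\]
with a uniformly bounded $r_1=r_1(t,x,y)$ such that
\begin{equation}\label{3.1}
\ln\frac{\bP u}u=\cE[\phi]+\ve\cK[\phi]+O\big(\ve|D\cE[\phi]|+\ve^2L\big).
\end{equation}
\end{lemma}

\begin{proof}
Regard $t$ as one more slow coordinate, with increments $\ve$ and momentum $p^0$. This replaces $H$ by $p^0+H$ and changes neither $r,\nu,\kappa$ nor $\cK$. Hence we may assume that $\phi$ does not depend on $t$. Put $p=\nabla\phi(x)$ and, summing over repeated indices,
\[
\Xi=\cL'r+\frac12\phi_{x_jx_k}\cL_{p_jp_k}r+\cL_{p_j}\big(r_{x_j}+\phi_{x_jx_k}r_{p_k}\big).
\]
Let $r_1\in\cB$ solve $(e^H-\cL)r_1=\Xi-\nu(\Xi)r$, $\nu(r_1)=0$. It is a smooth function of $x$, $\nabla\phi$ and $\nabla^2\phi$, and so it changes by $O(\ve L)$ when $x$ changes by $O(\ve)$. Expand $u(X_1,Y_1)$ in $X_1-x$, noting that each factor $(X_1-x)/\ve$ under the expectation amounts to a derivative of $\cL^\ve$ in $p$. This gives
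\begin{align*}
e^{-\phi/\ve}\bP u&=e^Hr+\ve(\Xi+\cL r_1)+O(\ve^2L)\\
&=\big(e^H+\ve\nu(\Xi)\big)(r+\ve r_1)+O(\ve^2L).
\end{align*}
Differentiating $\cL r=e^Hr$ twice in $p$ and applying $\nu$ we obtain
\begin{multline*}
e^{-H}\nu\big(\cL_{p_jp_k}r+\cL_{p_j}r_{p_k}+\cL_{p_k}r_{p_j}\big)\\
=H_{p_jp_k}+H_{p_j}H_{p_k}+H_{p_j}\nu(r_{p_k})+H_{p_k}\nu(r_{p_j}).
\end{multline*}
Since $\phi_{x_jx_k}H_{p_j}=\partial_{x_k}\cE[\phi]-H_{x_k}$, it follows from (\ref{2.2}) that $e^{-H}\nu(\Xi)=\cK[\phi]+O(|\nabla\cE[\phi]|)$, which yields (\ref{3.1}).
\end{proof}

\subsection{Proof of Lemma \ref{lem2.2}}\label{subsec3.2}
Since $H(x,0)=0$, the linearization of (\ref{2.3}) at $(a,0)$ or $(z,0)$ is $\dot q=Aq+\Sigma p$, $\dot p=-A^*p$, where $A=\bar B'$ and $\Sigma=H_{pp}$ at this point. Thus both points are hyperbolic, and their stable and unstable manifolds are smooth Lagrangian submanifolds contained in $\{H=0\}$. By convexity $\sigma(q,\dot q)=(p,\dot q)$ along solutions in $\{H=0\}$, and this is positive if $q\in K$ and $p\ne0$.

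(i) At $z$ choose a vector $e$ with $A^*e=\lambda e$ and $(\Sigma e,e)=2\lambda$. The subspace $p=-(e,q)e$ is invariant, and on it $(e,q)$ decays at the rate $\lambda$. Hence it is the stable subspace. Therefore the local stable manifold is the graph of $-\nabla W$ with $W(z)=0$ and $W''(z)=e\otimes e$. It contains the local stable hypersurface of the averaged equation, taken with $p=0$, so $W$ and $\nabla W$ vanish on this hypersurface. Thus $W=\ell^2/2$, and we choose the sign of $\ell$ by (A1).

(ii) At $a$ the unstable subspace is $q=\Gamma p$, where $\Gamma$ is the positive definite solution of $A\Gamma+\Gamma A^*+\Sigma=0$. So the local unstable manifold is the graph of $\nabla V_0$ with $V_0(a)=0$ and $V_0''(a)=\Gamma^{-1}$. We have $\sigma(x,v)\geq(\nabla V_0,v)$, with equality along the solutions in this manifold. Hence $V=V_0$ on $\{V_0\leq c_0\}$ for a small $c_0$, and $V\geq c_0$ elsewhere.

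By (A3), $V(q_t)=\int_{-\infty}^t(p_s,\dot q_s)ds$. Since $H(z,p)=0$ only for $p=0$, the curve $q_t$ does not reach $z$ in finite time. So it stays in $K\cap\Omega$ and $V(q_t)$ increases strictly.

For $c_0<c_1<\Delta$ the set $\{c_0\leq V\leq c_1\}$ is a compact subset of $K\cap\Omega$. The hypersurface $S=\{V_0=c_0\}$ is transversal to $\bar B$ because $(\bar B,\nabla V_0)<H(x,\nabla V_0)=0$. Let $\zeta(x)$ be the time in which the averaged flow brings $x$ to $S$. Then $(\bar B,\nabla\zeta)=-1$, and so $H(x,\eta\nabla\zeta)<0$ on our compact set for a small $\eta>0$. Thus $\sigma-\eta\,d\zeta$ is there a smooth strongly convex Finsler metric. Its geodesics normal to $S$ are the projections of solutions in the unstable manifold, and $V-c_0-\eta\zeta$ is the distance from $S$ at points where $c_0\leq V<c_1$. We use now a classical fact: an interior point of a shortest geodesic from $S$ lies off the cut locus, and near such a point the distance is smooth and is given by the neighboring normal geodesics (see \cite{LN}, and \cite{DD} for quadratic $H$). Since $c_1$ can be arbitrarily close to $\Delta$, (ii) follows.

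(iii) The solution in the stable manifold which starts over $x$ has the action $W(x)$. Hence $V(x)+W(x)\geq V(a,x)+V(x,z)\geq\Delta$, and (A3) identifies the cases of equality. The two tangent spaces in (A3) are the graphs of $V''(q_t)$ and $-W''(q_t)$, which gives the last assertion. \qed

\subsection{The rough upper bound}\label{subsec3.3}
Let $O_\rho$ be the open ball of radius $\rho$ around $z$. Fix $\rho$ so small that the local constructions at $z$ are valid in $O_{4\rho}$ and that $\cK[-W]\leq-\lambda/2$ there. This is possible since $\cK[-W](z)=-\lambda$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $O_\rho$ and supported in $O_{2\rho}$, and set $\Pi=\bar O_{3\rho}\setminus O_{\rho/2}$. Shift the time so that for $t\geq0$ the point $(q_t,p_t)$ lies in the local stable manifold and $q_t\in O_{\rho/4}$.

Let $K_\delta$ be the open $\delta$-neighborhood of $K$ and let $\tau$ be the exit time of $X_n$ from it. We take $\delta$ so small that the sets $\{H(x,\cdot)\leq0\}$ are uniformly bounded on $K_{2\delta}$ and
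\begin{equation}\label{3.2}
\bar K_\delta\setminus O_{\rho/2}\subset\Omega .
\end{equation}
Then $V$ is locally Lipschitz and $H(x,\nabla V)\leq0$ almost everywhere in $K_{2\delta}$. By (\ref{3.2}) we have $W\geq w_0$ on $\bar K_\delta\cap\Pi$ for some $w_0>0$, and each averaged trajectory which stays in $\bar K_\delta$ tends to $a$ or to $z$. A point of $\partial K_\delta$ with $V\leq\Delta$ does not belong to $\bar\Omega$. So by compactness there is $c>0$ such that for small $\ve$,
\begin{equation}\label{3.3}
\dist(x',\partial K_\delta)\leq C\ve\ \mbox{ and }\ V(x')\leq\Delta+c\ \ \Longrightarrow\ \ x'\in O_\rho\ \mbox{ and }\ \ell(x')\geq c.
\end{equation}

Fix the initial state $(X_0,Y_0)$ with $V(X_0)<\Delta$ and set $k=\ve e^{-\Delta/\ve}$. For $1-Ck\leq\theta<1$ define
\[
\cN(g)=E\sum_{n<\tau}\theta^ng(X_n,Y_n),\qquad\cM=1+k\,\cN(1).
\]
All estimates below are uniform in $\theta$ and $Y_0$. For bounded $g$ the Markov property gives
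\begin{equation}\label{3.4}
\cN(\theta\bP g-g)=E\,\theta^\tau g(X_\tau,Y_\tau)-g(X_0,Y_0).
\end{equation}

\begin{lemma}\label{lem3.2}
For each $\gamma>0$ and all small $\ve$,
\[
E\sum_{n\leq\tau}\theta^ne^{(V(X_n)-\Delta)/\ve}\leq e^{\gamma/\ve}\cM .
\]
\end{lemma}

\begin{proof}
Let $7\gamma<w_0$. Choose open balls $O'\ni a$ and $O''\ni z$, $O''\subset O_\rho$, on which $V$ varies by less than $\gamma$ and such that $W<\gamma$ on $O''$. The compact set $F=\bar K_\delta\setminus(O'\cup O'')$ contains no forward averaged trajectory, so all trajectories $\bar X_t(x)$ leave it before some time $t_0$. Let $g\leq1$ be smooth and equal to $1$ exactly on $F$. Then $\zeta(x)=\int_0^{t_0}(1-t/t_0)g(\bar X_t(x))dt$ satisfies
\[
(\bar B,\nabla\zeta)=-g+\frac1{t_0}\int_0^{t_0}g(\bar X_t)dt<0\quad\mbox{on }F.
\]
Multiplying $\zeta$ by a small constant we get $H(x,\nabla\zeta)<0$ on $F$.

Let $\hat V$ be either $V$ or $V_1=\min(V,\Delta-w_0)$. By convexity of $H$, a fine mollification $\phi$ of $(1-\eta)\hat V+\eta\zeta$ with a small $\eta>0$ satisfies $H(x,\nabla\phi)\leq-c$ on $F$ and $|\phi-\hat V|\leq\gamma$ near $\bar K_\delta$. By Lemma \ref{lem3.1} the function $u=u[\phi]$ satisfies $\bP u-u\leq-cu+Cu1_{O'\cup O''}$ on $K_\delta$. Hence (\ref{3.4}) yields
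\begin{equation}\label{3.5}
E\sum_{n\leq\tau}\theta^ne^{(\hat V(X_n)-\Delta)/\ve}\leq e^{4\gamma/\ve}\big(\cM+e^{(\hat V(z)-\Delta)/\ve}\cN(1_{O''})\big).
\end{equation}

To estimate the time spent in $O''$ we use $u'=\chi u[-W]$. Since $\cE[-W]=0$, and $-W\leq V_1-\Delta$ on $K_\delta\cap\Pi$, Lemma \ref{lem3.1} gives
\[
\bP u'-u'\leq-c\ve u'+Ce^{(V_1-\Delta)/\ve}\quad\mbox{on }K_\delta .
\]
Also $u'\leq C$ everywhere and $u'\geq ce^{-\gamma/\ve}$ on $O''$. By (\ref{3.4}) and (\ref{3.5}) with $\hat V=V_1$,
\[
\cN(1_{O''})\leq2e^{6\gamma/\ve}\big(\cM+e^{-w_0/\ve}\cN(1_{O''})\big).
\]
The left hand side is finite because $\theta<1$, and so it is at most $e^{7\gamma/\ve}\cM$. Now (\ref{3.5}) with $\hat V=V$ proves the lemma with $12\gamma$ in place of $\gamma$.
\end{proof}

Call a function $g$ \emph{negligible} if $|g|\leq e^{(V-\Delta-c)/\ve}$ on $K_\delta\times\cY$ for some $c>0$ and all small $\ve$. By Lemma \ref{lem3.2} such a function satisfies $\cN(|g|)\leq e^{-c/2\ve}\cM$.

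\subsection{The ascent from the sink}\label{subsec3.4}
Set
\[
s(x)=\ell(x)-\ell(q_0),\qquad\phi_0=\Delta-W-\frac{s^2}2,\qquad v_0=(\dot q_0,\nabla\ell(q_0)).
\]
Here $v_0>0$, since $\ell(q_0)<0$ and $W(q_t)$ has a negative derivative. By Lemma \ref{lem2.2}(iii) the function $V-\phi_0$ has the minimum $0$ at $q_0$, with the positive definite Hessian $N_0=(V+W)''+\nabla\ell\otimes\nabla\ell$, and
\begin{equation}\label{3.6}
\det N_0=v_0^2\,|\dot q_0|^{-2}\,{\det}'(V+W)''(q_0).
\end{equation}

\begin{lemma}\label{lem3.3}
The integral defining $\alpha$ converges. There is a function $0\leq U_0\leq Ce^{\phi_0/\ve}$, supported in a small neighborhood of $q_0$ and equal near $q_0$ to
\[
e^{\phi_0/\ve}r(q_0,p_0)\big(1+O(|x-q_0|+\ve)\big),
\]
such that
\begin{equation}\label{3.7}
k\,\cN(U_0)=\alpha(0)\sqrt{\frac{\det V''(a)}{\det N_0}}\;k\,\cN(1)+o(\cM).
\end{equation}
\end{lemma}

\begin{proof}
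We solve by characteristics, for $t\leq0$ and $x$ near $q_t$, the equations
\begin{equation}\label{3.8}
\cE[\phi]=0,\qquad\partial_t\psi+(H_p(x,\nabla\phi),\nabla\psi)+\cK[\phi]=0
\end{equation}
with $\phi(0,\cdot)=\phi_0$ and $\psi(0,\cdot)=0$. At $q_t$ the functions $\phi(t,\cdot)$ and $V$ have the same value and gradient, and their Hessians solve the same Riccati equation. Subtracting, we see that the inverse $Z_t$ of $N_t=\nabla^2(V-\phi)(t,q_t)$ satisfies the linear equation
\begin{equation}\label{3.9}
\dot Z=A_tZ+ZA_t^*-H_{pp},\qquad A_t=H_{px}+H_{pp}V''.
\end{equation}
Its solution remains positive definite for all $t\leq0$. Hence there are no focal points, and (\ref{3.8}) can be solved near $q_t$ on any bounded time interval. As $t\to-\infty$ the matrix $A_t$ tends to the linearization at $(a,0)$ of the flow on the unstable manifold, whose spectrum lies in the right half-plane. So $Z_t$ tends to the unique stationary solution of the limiting equation, which is $V''(a)^{-1}$.

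Since $N_0$ is invertible, the graph of $\nabla\phi_0$ is transversal to the unstable manifold of $(a,0)$. The stable manifold of this point is $\{p=0\}$. By the inclination lemma, for $t\leq-t_1$ the time $t$ image of the graph contains a graph through $(q_t,p_t)$ over a fixed ball around $a$, which tends to zero in $C^1$ as $t\to-\infty$. Take this ball small and in a norm in which the averaged flow contracts, and take $t_1$ large. Then the characteristics starting in the ball stay there until the time $-t_1$. Along them $\nabla^j\phi$, $j\geq1$, solves a linear equation whose matrix is close to its value at $(a,0)$, and so contracts backward in time. The inhomogeneous term is bounded by a constant times the derivatives of orders $1,\dots,j-1$, because $H(x,0)=0$. By induction all these derivatives decay exponentially as $t\to-\infty$. So does $\phi$, since $\phi(t,q_t)=V(q_t)$, and so does $\cK[\phi]$ with its derivatives, since $\kappa(x,0)=0$. The same argument applies now to the derivatives of $\psi$.

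Thus for some $0<\delta_1<\delta$ the functions $\phi$ and $\psi$ have bounded derivatives of each order on $\{t\leq0,\ |x-q_t|\leq\delta_1\}$, and there
\begin{equation}\label{3.10}
V-\phi\geq c|x-q_t|^2,\qquad|\phi|+|\nabla\phi|+|\psi-\psi_\infty|\leq Ce^{ct},
\end{equation}
where $\psi_\infty=\int_{-\infty}^0\cK[\phi](t,q_t)dt$. By (\ref{3.9}), $\frac d{dt}\ln\det Z=2\tr A_t-\tr(H_{pp}N_t)$, and so
\[
\cK[\phi](t,q_t)=\kappa-\tr H_{px}-\frac12\tr(H_{pp}V'')+\frac12\frac d{dt}\ln\det Z_t .
\]
Hence $\alpha(0)$ is well defined and $e^{\psi_\infty}$ is the coefficient in (\ref{3.7}).

Let $\chi_1$ be a smooth cutoff equal to $1$ near $0$ and supported in $\{|x|<\delta_1/2\}$. Set
\[
U_j(x,y)=\chi_1(x-q_{-j\ve})\,u[\phi+\ve\psi](-j\ve,x,y),\qquad0\leq j\leq J=[\ve^{-1}\ln^2\ve].
\]
By (\ref{3.8}) the right hand side of (\ref{3.1}) for $\phi+\ve\psi$ is $O(\ve^2)$. Estimating the effect of the cutoff by (\ref{3.10}) we obtain
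\begin{equation}\label{3.11}
\bP U_j=(1+O(\ve^2))U_{j+1}+O(e^{(V-c)/\ve}).
\end{equation}
Since $U_j$ vanishes outside of $K_\delta$, (\ref{3.4}) reads $\cN(U_j)=\theta\cN(\bP U_j)+U_j(X_0,Y_0)$, and the last term is at most $Ce^{V(X_0)/\ve}$. By (\ref{3.11}) and Lemma \ref{lem3.2},
\[
k\,\cN(U_j)=(1+O(\ve^2))\,k\,\cN(U_{j+1})+O(e^{-c/\ve}\cM).
\]
Finally, by (\ref{3.10}), $U_J=e^{\psi_\infty}+o(1)$ in a fixed neighborhood of $a$. Outside of this neighborhood $U_J$ is bounded and $V\geq c$, so that $k$ and $kU_J$ are negligible there. As $J\ve^2\to0$, (\ref{3.7}) follows.
\end{proof}

\subsection{The passage over the saddle}\label{subsec3.5}

\begin{lemma}\label{lem3.4}
The limit $\beta(0)$ exists and is positive. There are uniformly bounded functions $Q^\pm\geq0$ such that $Q^\pm(X_0,Y_0)\to0$, $Q^\pm\to1$ uniformly on $O_\rho\cap\{\ell\geq c\}$ for each $c>0$, and the following holds. For each $\gamma>0$ and small $\ve$ we have on $K_\delta$, up to negligible terms,
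\begin{equation}\label{3.12}
\begin{aligned}
\theta\bP Q^+-Q^+&\geq(1-\gamma)\frac{v_0\beta(0)}{2\pi}\,kU_0,\\
\theta\bP Q^--Q^-&\leq(1+\gamma)\frac{v_0\beta(0)}{2\pi}\,kU_0 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ be the standard normal distribution function, and set $\Lambda(l)=\ve\ln\Phi(l/\sqrt\ve)$ and $l_-=\max(-l,0)$. Differentiation and the usual expansion of the normal tail give
\begin{equation}\label{3.13}
\begin{gathered}
\ve\Lambda''=-\Lambda'(\Lambda'+l),\qquad0<\Lambda'-l_-\leq C\sqrt\ve,\\
|\Lambda''+1_{\{l<0\}}|\leq\frac{C\ve}{\ve+l^2},\qquad|\Lambda'''|\leq\frac C{\sqrt\ve}.
\end{gathered}
\end{equation}
We build a phase on $O_{3\rho}$ in three steps. Lemma \ref{lem3.1} will apply to it with $L=C/\sqrt\ve$.

\emph{Step 1.} The function $h(x,m)=H(x,m\nabla\ell(x))$ vanishes at $m=0$ and at $m=-\ell$. Hence
\[
h=m(m+\ell)G(x,m)
\]
with a smooth $G$. Since $G(z,0)=\lambda$ and $\rho$ is small, $G\geq\lambda/2$ for all arguments which occur below. The vector field $v=H_p(x,-\nabla W)$ has a hyperbolic sink at $z$, and $(v,\nabla\ell)=-\ell G(x,-\ell)$. In particular, its flow $v^t$ preserves $\{\ell=0\}$. The function $g=\cK[-W]+G(x,-\ell)$ vanishes on this hypersurface, and therefore
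\[
\ell(x)\ell_1(x)=-\int_0^\infty g(v^tx)dt
\]
defines a smooth function $\ell_1$, for which $(v,\nabla(\ell\ell_1))=g$. Along $q_t$ we have $G=-\frac d{dt}\ln|\ell|$. It follows that $\beta(0)$ exists and
\begin{equation}\label{3.14}
\beta(0)=|\ell(q_0)|^{-1}e^{-\ell(q_0)\ell_1(q_0)}.
\end{equation}

Set $\phi^1=\Lambda(\ell+\ve\ell_1)$, and write $m$ and $m'$ for $\Lambda'$ and $\Lambda''$ at $\ell+\ve\ell_1$. We claim that
\begin{equation}\label{3.15}
\cE[\phi^1]+\ve\cK[\phi^1]=O(\ve^{3/2}),\qquad\nabla\cE[\phi^1]=O(\sqrt\ve).
\end{equation}
By (\ref{3.13}), $m(m+\ell)=-\ve m'-\ve m\ell_1$. Thus $\cE[\phi^1]$ equals $-\ve m'G$ plus $\ve$ times a smooth function of $(x,m,\ve)$, which gives the second estimate. Furthermore, up to $O(\ve)$,
\begin{multline*}
\ve^{-1}\cE[\phi^1]+\cK[\phi^1]=m'\Big(\frac12h_{mm}-G\Big)\\
+m\Big((H_p,\nabla\ell_1)-\ell_1G+\frac12\tr(H_{pp}\nabla^2\ell)\Big)+\kappa,
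\end{multline*}
where $p=m\nabla\ell$. Replacing here $m$ by $\ell_-$ we make an error $O(\sqrt\ve)$. After that the coefficient of $m'$ is $O(|\ell|)$, and so by (\ref{3.13}) we may replace $m'$ by $-1_{\{\ell<0\}}$ with the same error. The resulting expression is $\kappa(x,0)=0$ where $\ell\geq0$, and it is $g-(v,\nabla(\ell\ell_1))=0$ where $\ell<0$. This proves (\ref{3.15}).

\emph{Step 2.} Next, we give the error a definite sign. Let $\xi=\ell/\sqrt\ve$ and $\Theta(\xi)=\operatorname{arcsinh}(\xi/C_1)$ with a large constant $C_1$, and set
\[
\phi^{2,\pm}=\phi^1\pm\ve^{5/4}\Theta(\xi).
\]
The added term is $o(\ve)$. Its gradient is $\pm\ve^{3/4}\Theta'\nabla\ell$, and so it changes $\cE+\ve\cK$ by
\[
\pm\Big(\ve^{3/4}\Theta'h_m+\frac12\ve^{5/4}\Theta''h_{mm}\Big)+O(\ve^{3/2}).
\]
Here $h_m=(2m+\ell)G+O(\ve)$ lies between $c\sqrt\ve(1+|\xi|)$ and $C\sqrt\ve(1+|\xi|)$, while $\Theta'=(C_1^2+\xi^2)^{-1/2}$ and $|\Theta''|\leq\Theta'/C_1$. So for large $C_1$ the expression in parentheses lies between $c\ve^{5/4}$ and $C\ve^{5/4}$. Since $\Theta''h_m=O(\sqrt\ve)$, we still have $\nabla\cE[\phi^{2,\pm}]=O(\sqrt\ve)$.

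\emph{Step 3.} Finally, we cut the optimal path at $q_0$ by setting
\[
\phi^\pm=\phi^{2,\pm}+\Lambda(s),\qquad u^\pm=u[\phi^\pm],\qquad Q^\pm=\chi u^\pm .
\]
Put $\mu=\Lambda'(s)$ and $\varrho=|x-q_0|+\sqrt\ve$. By (\ref{3.13}), $\mu=O(\varrho)$, $\ve\Lambda''(s)=O(\mu\varrho)$, and the gradients of both $\phi^{2,\pm}$ and $\phi^\pm$ are $p_0+O(\varrho)$. Hence the term $\Lambda(s)$ changes $\cE$ by $\mu(v_0+O(\varrho))$, while it changes $\ve\cK$ and $\ve\nabla\cE$ by $O(\mu\varrho)$. Lemma \ref{lem3.1} yields
\begin{equation}\label{3.16}
\frac{\bP u^\pm}{u^\pm}=1\pm\omega^\pm+\mu(v_0+O(\varrho)),\qquad\omega^\pm\geq c\ve^{5/4}.
\end{equation}
The term $\omega^\pm$ absorbs the effect of the factor $\theta$ in (\ref{3.12}). Moreover,
\begin{equation}\label{3.17}
u^\pm\leq Ce^{-(\ell_-^2+s_-^2)/2\ve},\qquad\mu u^\pm\leq Ce^{-(\ell_-^2+s^2)/2\ve}.
\end{equation}

On $\bar K_\delta\cap\Pi$ we have $\ell<0$ by (\ref{3.2}). If $V+W=\Delta$ at a point of this set then it is $q_t$ with $t<0$, so that $W>W(q_0)$ and $s<0$ there. By compactness and (\ref{3.17}), $u^\pm1_\Pi$ is negligible, and hence so is the error caused by $\chi$.

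Similarly, $V+(\ell_-^2+s^2)/2>\Delta$ on $\bar K_\delta\cap\bar O_{3\rho}$ except at $q_0$. For $\ell<0$ this follows from Lemma \ref{lem2.2}, while for $\ell\geq0$ we have $V\geq\Delta$ and $s>0$. Therefore $\mu u^\pm$ is negligible outside of any fixed neighborhood of $q_0$, and the same is true for $kU_0$. Near $q_0$ the asymptotics $\Phi(-\xi)\sim\Phi'(\xi)/\xi$ as $\xi\to\infty$ and (\ref{3.14}) give
\begin{align*}
\mu u^\pm&=\sqrt{\frac\ve{2\pi}}\,e^{-s^2/2\ve}\,\Phi\Big(\frac{\ell+\ve\ell_1}{\sqrt\ve}\Big)r(x,\nabla\phi^\pm)(1+o(1))\\
&=\frac{\beta(0)}{2\pi}\,kU_0\,\big(1+O(|x-q_0|)+o(1)\big).
\end{align*}
Choosing the neighborhood small in terms of $\gamma$ we derive (\ref{3.12}) from (\ref{3.16}).

By (\ref{3.17}) the functions $Q^\pm$ are bounded and $Q^\pm(X_0,Y_0)\leq Ce^{(V(X_0)-\Delta)/\ve}$. Where $\ell\geq c$ we have $\phi^\pm=o(\ve)$ and $\nabla\phi^\pm\to0$, and so $u^\pm\to1$.
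\end{proof}

\subsection{Proof of Theorem \ref{thm2.3} and Corollary \ref{cor2.4}}\label{subsec3.6}
By (\ref{3.3}) and Lemmas \ref{lem3.2} and \ref{lem3.4},
\[
E\,\theta^\tau Q^\pm(X_\tau,Y_\tau)=E\,\theta^\tau+o(\cM).
\]
Apply $\cN$ to (\ref{3.12}), use (\ref{3.4}), (\ref{3.6}) and (\ref{3.7}), and recall that $\gamma$ is arbitrary. With $R$ given by (\ref{2.4}) at $t=0$ we obtain
\begin{equation}\label{3.18}
E\,\theta^\tau=Rk\,\cN(1)+o\big(1+k\,\cN(1)\big)
\end{equation}
uniformly in $\theta$. In particular, $k\,\cN(1)$ is bounded. Letting $\theta\uparrow1$ we see that $\tau<\infty$ almost surely and $Rk\,E\tau\to1$.

Next, take $\theta=e^{-bRk}$ with $b>0$. Since $\cN(1)=(1-E\theta^\tau)/(1-\theta)$, (\ref{3.18}) gives $Ee^{-bRk\tau}\to(1+b)^{-1}$. Thus $Rk\tau$ converges in distribution to the exponential law of mean one. The origin of time on the optimal path could be moved to any later point without changing $\tau$, and so $R$ does not depend on $t$.

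We return now to the original slow motion. The time $\tau^\ve$ lies between the exit times of $\tilde X_n$ from $K_{\delta/2}$ and from $K_{2\delta}$. These have the same asymptotics, which proves (\ref{1.4}). Lemma \ref{lem3.2} with $\theta\uparrow1$ shows that for each $c>0$, with probability tending to one, $V(\tilde X_n)\leq\Delta+c$ until the exit from $K_{2\delta}$. By (\ref{3.3}) this implies that $X^\ve_{\tau^\ve}\notin\bar\Omega$, completing the proof of Theorem \ref{thm2.3}. \qed

In the setup of Corollary \ref{cor2.4} the root $p(x)$ is the zero of the smooth function $H(x,p)/p$, whose derivative in $p$ is positive. So it is smooth on $[a,z]$, positive inside and zero at the ends. Its graph is a trajectory of (\ref{2.3}) which satisfies (A3), and $V'=p$, $W=\Delta-V$ along it. As $t\to\infty$ we have $|\dot q_t|\sim\lambda|z-q_t|$ and, by (\ref{3.14}), $\beta(t)^{-1}\sim\sqrt{|p'(z)|}\,|z-q_t|$. It remains to let $t\to\infty$ in (\ref{2.4}) and to substitute $ds=dx/H_p$. \qed

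\section{Continuous time case}\label{sec4}

\subsection{Basic estimates}\label{subsec4.1}
The principal eigenvalue $H$ of the elliptic operator $\cL(x,p)$ is simple and isolated, it is convex in $p$, and $H,r,\nu$ are smooth in $(x,p)$. For $p=\nabla\phi$ and a smooth function $g(x,y)$,
\[
e^{-\phi/\ve}\cG(e^{\phi/\ve}g)=\cL g+\ve\Big(\frac12\phi_{x_jx_k}\cL_{p_jp_k}g+\cL_{p_j}\partial_{x_j}g\Big)+\frac{\ve^2}2\tr(\varsigma\varsigma^*\nabla_x^2g).
\]
As before, $t$ can be regarded as an extra slow coordinate. Define $\Xi$ as in Lemma \ref{lem3.1} with $\cL'=0$, and let $(H-\cL)r_1=\Xi-\nu(\Xi)r$. Differentiating $\cL r=Hr$ twice in $p$ we obtain the identity used in that lemma, without the factor $e^{-H}$ and the term $H_{p_j}H_{p_k}$. So with $\kappa$ given by (\ref{2.6}) the function $u[\phi]=e^{\phi/\ve}(r+\ve r_1)$ satisfies
\begin{equation}\label{4.1}
\frac{(\ve\partial_t+\cG)u}u=\cE[\phi]+\ve\cK[\phi]+O\big(\ve|D\cE[\phi]|+\ve^2L+\ve^3|D^4\phi|\big).
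\end{equation}
All phases used in Section \ref{sec3} have $|D^4\phi|\leq C/\ve$, and so the last term is $O(\ve^2)$.

\subsection{Proof of Theorem \ref{thm2.5}}\label{subsec4.2}
Set $\cN(g)=E\int_0^\tau\theta^tg(X^\ve_t,\xi_t)dt$. By Dynkin's formula, (\ref{3.4}) holds with $\cG g+g\ln\theta$ in place of $\theta\bP g-g$. Lemma \ref{lem2.2} and the constructions of all phases involve only $H$ and $\kappa$. Hence, using (\ref{4.1}) instead of (\ref{3.1}), we obtain Lemmas \ref{lem3.2} and \ref{lem3.4} with this substitution. The sum in Lemma \ref{lem3.2} becomes the integral up to $\tau$ plus the term at $\tau$.

In Lemma \ref{lem3.3} the index $j\in[0,J]$ is now continuous, and (\ref{3.11}) becomes $\cG U_j=\partial_jU_j+O(\ve^2)U_j+O(e^{(V-c)/\ve})$. Therefore
\[
\frac d{dj}\,k\,\cN(U_j)=O(\ve^2)\,k\,\cN(U_j)+O(e^{-c/\ve}\cM),
\]
and Gronwall's inequality gives (\ref{3.7}). We arrive again at (\ref{3.18}) and conclude as in Section \ref{subsec3.6}, using that $\cN(1)=(1-E\theta^\tau)/|\ln\theta|$. The assertion on the exit point follows from (\ref{3.3}) and the term at $\tau$ in Lemma \ref{lem3.2}. \qed

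\section{Appendix}\label{sec5}

Here we prove Proposition \ref{prop2.1}.

\subsection{Markov chains and chains with memory}\label{subsec5.1}
In the case (M) take $(\tilde X_n,Y_n)=(X_n^\ve,\xi_n)$ and let $\cB$ consist of all bounded measurable functions. The operator $\cL(x,p)$ has the kernel $e^{(p,B(x,y))}\pi(x,y,y')$, which is bounded away from zero and infinity, and the spectral assertions follow from the Birkhoff--Hopf theorem.

The other two cases will be reduced to the following scheme. Given a mixing subshift of finite type, let $\cY$ consist of the pairs $(w,n)$, where $w=(\dots,w_{-1},w_0)$ is an admissible sequence and $n\in\{0,1,\dots,\infty\}$ is called the age. Two states are $j$-close if their last $j$ symbols agree and their ages are either equal or both at least $j$. For a fixed $\vartheta<1$ let $\cB$ be the space of bounded functions which vary by $O(\vartheta^j)$ between $j$-close states. Suppose that for each admissible $i$ the chain moves
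\begin{equation}\label{5.1}
\mbox{from }(x,w,n)\mbox{ to }(x+\ve b_i,wi,n+1)\mbox{ with probability }\pi_i,
\end{equation}
where $b_i$ and $\pi_i$ depend on $(x,\ve,w,n)$. Suppose also that for each $l$ the derivatives of $b_i$ and $\ln\pi_i$ in $(x,\ve)$ of orders $0,\dots,l$ are bounded in $\cB$ on some interval $|\ve|\leq\ve_l$.

Then $\cL^\ve$ has the required smoothness. On the states of infinite age $\cL$ is a Ruelle operator, and so it has a simple leading eigenvalue $e^{H}$ with a spectral gap (see \cite{Bow}). By bounded distortion $e^{-nH}\cL^n1$ is bounded away from zero and infinity on all of $\cY$. The functions vanishing at infinite age form an invariant subspace. They are $O(\vartheta^n)$ at age $n$, whence the norm of $\cL^n$ on this subspace is $O(\vartheta^ne^{nH})$. So $e^H$ is simple and isolated on $\cB$, as well, and $r=\lim e^{-nH}\cL^n1$ is bounded away from zero. In both constructions below the sums of the increments $b_i$ at $\ve=0$ differ from $\sum_jB(x,\xi^x_j)$ by a bounded amount, and so this $H$ is the limit (\ref{2.1}).

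\subsection{Fully coupled expanding maps}\label{subsec5.2}
Substitute for $x$ in $B$ and $f$ a smooth periodic map of $\bbR^d$ which is the identity on a large ball. Then we may regard $x$ as a point of a torus. Lift $f$ to the line, so that $f(x,y+1)=f(x,y)+N$ with $N\geq2$, and let $F_\ve(x,y)=(x+\ve B(x,y),f(x,y))$. The fixed points of the lifts $f(x,\cdot)$ form a normally expanding torus on which $F_0$ is the identity. By the persistence theorem \cite{HPS}, for each $l$ and small $|\ve|$ the map $F_\ve$ has an invariant graph $y=y_*(x,\ve)$ of class $C^l$ in $(x,\ve)$.

Replace $y$ by $y-y_*(x,\ve)$. This changes neither the slow motion nor the initial distribution. Now $B$ and $f$ depend on $\ve$, but $f(x,0)=0$. So $F_\ve$ has inverse branches $\Psi_i$, $0\leq i<N$, which map $\bbR^d\times[0,1]$ into itself and satisfy $F_\ve\Psi_i(x,y)=(x,y+i)$.

Let $\mathbf w$ be the word formed by the branches which the orbit uses in its first $n$ steps. By induction, given $\mathbf w$, the point $(X_n^\ve,\xi_n)$ is distributed on a graph over $0\leq y\leq1$ whose slope is $\ve u_{\mathbf w}(x,y,\ve)$, with a density in $y$ whose logarithmic derivative is $v_{\mathbf w}(x,y,\ve)$. Here $u_\emptyset=v_\emptyset=0$ and, with $J_{\mathbf w}=f_y+\ve f_xu_{\mathbf w}$,
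\begin{align*}
u_{\mathbf wi}&=\frac{u_{\mathbf w}+B_y+\ve B_xu_{\mathbf w}}{J_{\mathbf w}}\circ\Psi_i,\\
v_{\mathbf wi}&=\frac{v_{\mathbf w}-\big(\partial_y+\ve(u_{\mathbf w},\nabla_x)\big)\ln J_{\mathbf w}}{J_{\mathbf w}}\circ\Psi_i .
\end{align*}

Fix $\vartheta\in(\lambda_0^{-1},1)$. At $\ve=0$ the derivative of $(\ve,x,y)\mapsto(\ve,\Psi_i(x,y))$ is block triangular with the diagonal $(1,I,1/f_y)$. After a rescaling of the three variables its norm is arbitrarily close to $1$ for small $|\ve|$. Differentiating the recursion $j\leq l$ times in $(x,y,\ve)$ we see that $D^ju_{\mathbf wi}$ is the sum of a linear image of $D^ju_{\mathbf w}$, of norm less than $\vartheta$, and of terms containing only lower derivatives. By induction on $j$ the functions $D^ju_{\mathbf w}$ are uniformly bounded, and they differ by $O(\vartheta^n)$ for two words with the same last $n$ symbols. The same argument applies then to $v_{\mathbf w}$, with the loss of one derivative.

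Let $\tilde X_n$ be the slow coordinate of the endpoint $y=0$ of the above graph. If $\tilde X_n=x$ then the graph is $x+\ve g(y)$, where $g'=u_{\mathbf w}(x+\ve g,y,\ve)$ and $g(0)=0$, and the density is proportional to $\exp\int_0^yv_{\mathbf w}$, the integral being taken along the graph. Define $y_i$ by $f(x+\ve g(y_i),y_i)=i$. Then (\ref{5.1}) holds for the full shift on $N$ symbols, where $\mathbf w$ consists of the last $n$ symbols of $w$, $\pi_i$ is the mass of $[y_i,y_{i+1}]$, and
\[
b_i=g(y_i)+B(x+\ve g(y_i),y_i).
\]
The estimates on $u_{\mathbf w}$ and $v_{\mathbf w}$ give the required bounds in $\cB$ and the extension to infinite age. Finally, $|X^\ve_n-\tilde X_n|\leq\ve\sup|g|\leq C\ve$.

\subsection{Gibbs measures}\label{subsec5.3}
We may assume that the subshift is two-sided, and we use a nonlinear version of Sinai's reduction to one-sided functions. For $w=(\dots,w_{-1},w_0)$ let $w^*$ be its extension by a fixed admissible future which depends only on $w_0$. For small $|\ve|$ the maps $x\mapsto x+\ve B(x,\omega)$ are diffeomorphisms. If $\omega$ and $\omega'$ have the same negative coordinates, let $h^n_{\omega,\omega'}(x)=x+\ve g^n_{\omega,\omega'}(x,\ve)$ be the result of $n$ steps backward along $\omega$ followed by $n$ steps forward along $\omega'$.

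For any $\eta>0$ and $l$ the derivatives in $(x,\ve)$ of orders $1,\dots,l$ of $n$-fold compositions of these maps, and of their inverses, are $O(e^{\eta n})$ when $|\ve|$ is small. The functions $B(\cdot,T^{-n}\omega)$ and $B(\cdot,T^{-n}\omega')$ differ by $O(\vartheta_0^n)$ with some $\vartheta_0<1$, and by interpolation we may use the same $\vartheta_0$ for all their derivatives. Hence $g^{n+1}-g^n=O(\vartheta_0^ne^{\eta n})$ in $C^l$, and the same bound holds for the change of $g^n$ when the two sequences are altered outside of $[-2n,2n]$. Thus $g^n$ is bounded in $C^l$, converges exponentially fast, and is uniformly H\"older continuous in the sequences, with exponents independent of $l$.

Let $w$ be the past of $\xi_n=T^n\xi_0$, including the coordinate $0$, and set $Y_n=(w,n)$ and $\tilde X_n=h^n_{\xi_n,w^*}(X_n^\ve)$. Then $\tilde X_0=x$ and $|\tilde X_n-X^\ve_n|\leq C\ve$. If $i$ is the next symbol then
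\[
\tilde X_{n+1}=h^{n+1}_{Tw^*,(wi)^*}\big(\tilde X_n+\ve B(\tilde X_n,w^*)\big).
\]
For a Gibbs measure the conditional probability of an admissible $i$ given $w$ is positive and H\"older continuous \cite{Bow}. So we have again a chain of the form (\ref{5.1}), and the proof of Proposition \ref{prop2.1} is complete. \qed

\end{document}
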